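\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\def\E{\mathbb{E}}
\def\R{\mathcal{R}}
\def\Gap{\mathrm{Gap}}

\begin{document}

\title{Multiple Choice Balls-into-Bins Below $\ln\ln n$:\\ Tight Bounds for the Heavily Loaded Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Balls arrive one at a time. Each draws $d$ of $n$ bins from a fixed distribution and is placed for good in one of them. The best known bound on the gap between the maximum and the average load is $\Theta(\ln\ln n/d)$, and V\"ocking proved that for $n$ balls no distribution and no placement rule can do better. We show that this barrier disappears in the heavily loaded case, and we determine the true tradeoff between load and probes. For every fixed $d\ge2$, the optimal long-run gap is $(1+o(1))\ln^{(d)}n/\ln^{(d+1)}n$, where $\ln^{(d)}$ is the $d$-fold iterated logarithm. A simple rule attains this gap for every number $m\ge n\ln^2n$ of balls. The lower bound holds for all distributions, however correlated, and for all online rules. A constant gap can be maintained if and only if $d\ge\log^*n-O(1)$. Finally, if $m\ge Cn\ln^5n$ is known in advance, two choices suffice for a final maximum load of at most $\lceil m/n\rceil+1$.
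\end{abstract}

\section{Introduction}
When $m$ balls are placed into $n$ bins, the \emph{gap} is the maximum load minus $m/n$. Azar et al.~\cite{ABKU} showed that for $m=n$, sending each ball to the least loaded of $d\ge 2$ uniformly random bins gives a gap of $\ln\ln n/\ln d+O(1)$. V\"ocking~\cite{V} improved this to
\begin{equation}\label{eq:left}
\frac{\ln\ln n}{d\ln\phi_d}+O(1),\qquad 1.6<\phi_d<2,
\end{equation}
by drawing one bin from each of $d$ groups and breaking ties asymmetrically. He also proved that, for $m=n$, the bound (\ref{eq:left}) is optimal up to the additive constant over all distributions on $d$-tuples of bins and all sequential placement rules. Berenbrink et al.~\cite{BCSV} extended both upper bounds to every $m$; see also \cite{TW}.

Park~\cite{Park} asked for the best tradeoff between the maximum load and the message cost of non-adaptive schemes, that is, schemes with a fixed number of probes. In Park's $(k,d)$-choice process, $k$ balls share $d$ uniform probes. A constant number of probes per ball then gives a constant maximum load, provided the balls come in batches of polylogarithmic size. For $m>n$ and $d\ge2k$, the gap is at most $\ln\ln n/\ln\lfloor d/k\rfloor+O(1)$.

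In all these results, a bounded number of probes leaves a gap of order $\ln\ln n$. For independent uniform probes this is unavoidable for every $m\ge n$ \cite{AMRU}. V\"ocking's lower bound for general distributions, however, is a statement about $n$ balls. Is (\ref{eq:left}) still optimal when $m\gg n$? If it is not, how small a gap can $d$ probes maintain, and how many probes does a constant gap need?

This paper answers these questions. The optimal gap is asymptotic to $\ln\ln n/\ln\ln\ln n$ with two choices and to $\ln\ln\ln n/\ln\ln\ln\ln n$ with three, and each further choice takes one more logarithm. We know of no earlier algorithm in this model with gap $o(\ln\ln n)$ for any fixed $d$.

The resource that appears when $m\gg n$ is the space \emph{below} the average. Keeping a $1/D^2$ fraction of the bins about $D$ balls below the average raises the other bins by only $1/D$. Such a \emph{reservoir} absorbs rare overflows from the other bins, and it overflows itself with probability at most $e^{-D}$. The next reservoir can therefore be exponentially smaller and deeper. Each reservoir costs one probe. Our lower bound shows that no algorithm can gain more from a probe.

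Several ingredients have precedents. Unequal groups were studied by Mitzenmacher and V\"ocking~\cite{MV}. Passing overflow to smaller tables is the idea of multilevel hashing~\cite{BK} and of hashing with a backyard~\cite{Iceberg}. Our upper bound uses the hyperbolic cosine potential of Peres et al.~\cite{PTW} to start a layered induction, as in \cite{TW}. It obtains concentration from two potentials with different parameters, as in \cite{LS}. The phases in our lower bound follow the approach of \cite{ABKU,V}. The distinction between one prescribed time and typical times was drawn for two-thinning by Feldheim et al.~\cite{FGL}, and successive thresholds are used to level the loads in \cite{LPY,FGL,BKSS26}. Constant gaps are known in stronger models, where a ball may keep probing until it is accepted \cite{BKSS13} or may be moved later (see \cite{BKSS26}).

After stating the results, we fix the notation and define our process in Section~\ref{sec:model}. Section~\ref{sec:prop} collects its basic properties. Sections~\ref{sec:up} and~\ref{sec:lo} prove the upper and lower bounds, with the proofs of the lemmas deferred to Section~\ref{sec:lemmas}. Section~\ref{sec:con} lists open problems.

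\subsection{Main Results}
We work in the model of V\"ocking's lower bound.
\begin{framed}
\noindent{\bf A $d$-choice algorithm:}\\
A distribution $\mu$ on $d$-tuples of bins is fixed in advance, and the bins start empty. Each ball draws a tuple from $\mu$, independently of the past. It is placed irrevocably into a bin of its tuple before the next ball arrives. The decision may be randomized and may depend on the entire history.
\end{framed}
Let $\Gap(m)$ be the gap after $m$ balls, and let $\exp^{(j)}$ be the $j$-fold iterated exponential. Define
\[
g_d(n)=\min\left\{g\in\{1,2,\ldots\}\;:\;\exp^{(d-1)}(g^g)\ge n\right\}.
\]
For fixed $d$ we have $g_d(n)=(1+o(1))\ln^{(d)}n/\ln^{(d+1)}n$. In the next two theorems, $d$ may depend on $n$.

\begin{theorem}\label{thm:up}
For every $\epsilon>0$ there is $C$ such that the following holds for all $n\ge C$ and $d\ge2$. There is a $d$-choice algorithm such that, for every $m\ge n\ln^2n$,
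\[
\Gap(m)\le(1+\epsilon)g_d(n)+C
\]
with probability at least $1-n^{-10}$, and also in expectation. Its probes are independent. Its decision is a function of the probed loads and of the number of balls placed so far.
\end{theorem}

\begin{theorem}\label{thm:lo}
For every $\epsilon>0$ there is $C$ such that the following holds whenever $d\ge 2$ and $g_d(n)\ge C$. Fix any $d$-choice algorithm and any $\lceil n\ln n\rceil$ consecutive values of $m$. With probability at least $1-1/n$, all but an $\epsilon$ fraction of these values satisfy
\[
\Gap(m)\ge(1-\epsilon)g_d(n).
\]
\end{theorem}

Let $M(d,n)$ be the infimum of $\limsup_{m\to\infty}\E[\Gap(m)]$ over all $d$-choice algorithms. Since $g_d(n)$ is bounded exactly when $d\ge\log^*n-O(1)$, the two theorems give the following tradeoff.
\begin{corollary}
For every fixed $d\ge2$,
\[
M(d,n)=(1+o(1))\frac{\ln^{(d)}n}{\ln^{(d+1)}n}.
\]
For $d=d(n)\ge2$, we have $M(d,n)=O(1)$ if and only if $d\ge\log^*n-O(1)$.
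\end{corollary}

By V\"ocking's lower bound, Theorem~\ref{thm:up} cannot extend to $m=O(n)$. The exceptional values of $m$ in Theorem~\ref{thm:lo} are also necessary, because an algorithm that aims at one prescribed time can be almost perfect at that time.
\begin{theorem}\label{thm:known}
Let $n$ be sufficiently large, and let $m$ be such that $\delta=1100\,(n\ln^5n/m)^{1/4}\le1$. There is a $2$-choice algorithm, depending on $m$, whose maximum load after $m$ balls is at most $\lceil m/n+\delta\rceil$ with probability $1-O(n^{-2})$.
\end{theorem}

These results are asymptotic, and the constants in the proofs are large. They concern the maximum load only: our algorithms keep a few bins far below the average on purpose.

\subsection{Applications}
In a hash table or a distributed store, $\mu$ is realized by $d$ hash functions, and a lookup inspects $d$ locations in parallel. Theorems~\ref{thm:up} and~\ref{thm:lo} determine the spare capacity per server needed by a growing store that never moves an item. Theorem~\ref{thm:known} shows that $n$ buckets of capacity $c\gg\ln^5n$ can be filled with $cn-o(n)$ items, using two hash functions and no moves.

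The upper bound also applies to rounds in which $k$ balls share $d\ge2k$ probes, since each ball can be given $\lfloor d/k\rfloor$ of them. With non-uniform probes and a count of the balls, the heavily loaded bound $\ln\ln n/\ln\lfloor d/k\rfloor+O(1)$ of \cite{Park} is thus replaced by $O(g_{\lfloor d/k\rfloor}(n))$, for $m\ge n\ln^2n$ and at the same message cost.

\section{Model, Notations, and Definitions}\label{sec:model}
\subsection{The Model and Notations}
Time $m$ is the moment just after the $m$th ball is placed. Both bounds are phrased in terms of an integer target $G$ for the gap. We always assume that $G$ exceeds a sufficiently large constant, and we use the following notation.
\begin{itemize}
\item $\ell=\ln G$.
\item $x_v(m)$ is the load of bin $v$ at time $m$.
\item $u_v(m)=m/n+G-x_v(m)$ is the \emph{room} of bin $v$. The bin is \emph{full} if $u_v<1$.
\item $s^+=\max(s,0)$ and $s^-=\max(-s,0)$.
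\end{itemize}
At all times $\sum_vu_v=Gn$. The gap is at most $G$ exactly when all rooms are nonnegative.

\subsection{Definitions}
Let $G\le\ln\ln n$; in particular, $n$ is large. Put
\[
D_2=(G/\ell^7)^G,\qquad D_{j+1}=\min\{e^{D_j/4},\,2\ln n\},
\]
and stop at the first index $J\ge2$ with $D_J\ge2\ln n$. Partition the bins into groups $V_1,\ldots,V_J$ of sizes $n_j=\lambda_jn$, where
\[
n_2=\lceil n\ell^2/G\rceil,\qquad n_j=\lceil n/D_j^2\rceil\quad(3\le j\le J),
\]
and $V_1$ takes the remaining bins. We call $V_1,V_2$ the \emph{main groups} and $V_3,\ldots,V_J$ the \emph{reservoirs}. Write $\lambda=\lambda_2$ and $\eta=\sum_{j\ge3}\lambda_j$. The $D_j$ increase, and they at least double at every step except possibly the last. Hence $J=O(\ln\ln n)$ and
\begin{equation}\label{eq:small}
\eta\le\sum_{j\ge3}\lambda_jD_j\le\frac4{D_2}\le\frac\lambda{500}.
\end{equation}
Also $n_1\ge n/2$, and every group has at least $n/(4\ln^2n)$ bins.

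Let $a=G/\ell^3$. Give the bins of $V_2$ the weight $a_v=a$, and all other bins the weight $a_v=1$. Let $U=Gn/(n_1+an_2)$. Since $a\lambda\le2/\ell$, we have
\[
n\le n_1+an_2\le(1+2/\ell)n,\qquad (1-2/\ell)G\le U\le G,\qquad \sum_va_v\le2n.
\]
The \emph{score} of a bin is
\[
z_v=\begin{cases}U-u_v/a_v,&v\in V_1\cup V_2,\\ D_j-u_v,&v\in V_j,\ j\ge3.\end{cases}
\]
Put $y_v=a_vz_v$. In each step $y_v$ falls by $1/n$, and it also rises by $1$ if $v$ receives the ball.

\begin{definition}{\bf The reservoir process $\R(G)$.}
Each ball probes independent uniform bins $v_j\in V_j$, $1\le j\le J$. Let $w$ be whichever of $v_1,v_2$ has the smaller score. All ties go to the smaller group index.
\begin{enumerate}[(1)]
\item If some probed bin has a negative score, the ball goes to the probed bin with the smallest score.
\item Otherwise it goes to the first bin among $w,v_3,\ldots,v_J$ that is not full, or to $w$ if all of these are full.
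\end{enumerate}
\end{definition}
For $J=2$, the process simply picks the probed bin with the larger value of $u_v/a_v$.

\section{Key Properties of the Reservoir Process}\label{sec:prop}
\noindent{\bf Properties of $\R(G)$:}
\begin{enumerate}[(i)]
\item If the ball goes to a main group, it goes to $w$.
\item A bin of $V_j$, $j\ge3$, with a positive score receives the ball only if $v_1$ and $v_3,\ldots,v_{j-1}$ are full.
\item A full bin receives the ball only if $v_1$ and $v_3,\ldots,v_J$ are full. Reservoir bins always have $u_v\ge0$.
\item $\sum_{v\in V_1\cup V_2}a_vz_v=\sum_{v\notin V_1\cup V_2}u_v$.
\end{enumerate}
\begin{proof}
A bin with a negative score is not full. If $w$ is full, then $z_{v_1}\ge z_w>U-1$, so $v_1$ is full. Properties (i)--(iii) now follow from the rule, which never uses a full reservoir bin. Property (iv) follows from $(n_1+an_2)U=Gn=\sum_vu_v$.
\end{proof}

Let $\hat z_v=z_v$ in the main groups, and let $\hat z_v=\min(z_v,0)$ in the reservoirs. We use the potential
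\[
\Phi_\alpha=\sum_va_v\cosh(\alpha\hat z_v).
\]
An overflow into a reservoir costs nothing in this potential. This is why the following inequality holds in every reachable state, and hence why $m$ can be arbitrarily large. Let $\alpha_0=\lambda/500$.

\begin{lemma}\label{lem:drift}
For $0<\alpha\le\alpha_0$ and every history up to time $m$,
\[
\E[\Phi_\alpha(m+1)\mid\text{history}]\le\Big(1-\frac{\alpha\lambda}{70n}\Big)\Phi_\alpha(m)+\alpha\lambda .
\]
\end{lemma}

Let $\nu_j(h)$ be the fraction of the bins of $V_j$ whose score exceeds $h$. Put
\[
W=\lceil G^2\ln n\rceil,\qquad\theta=1100\,\ell/\alpha_0=O(G/\ell).
\]
The next two lemmas are the base and the step of a layered induction.
\begin{lemma}\label{lem:base}
At any fixed time $m\ge Wn$, with probability at least $1-n^{-17}$, we have $\nu_1(\theta)\le G^{-4}$ and $y_v\le W/2$ for all bins $v$.
\end{lemma}

\begin{lemma}\label{lem:step}
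Fix a group $V_j$, a time $m\ge Wn$, and reals $h\ge0$, $k>0$ and $0<\rho\le e^{-2}$ with $\rho^k\le1/4$. Let $\mathcal H$ be the event that both of the following hold:
\begin{enumerate}[(a)]
\item $y_v(m-Wn)\le W/2$ for all $v\in V_j$;
\item at each time in $[m-Wn,m)$, every $v\in V_j$ with $y_v>h$ receives the next ball with conditional probability at most $\rho/n$.
\end{enumerate}
The probability that $\mathcal H$ holds and more than $\rho^{k/100}n_j$ bins of $V_j$ have $y_v(m)>h+1+k$ is at most $n^{-19}$.
\end{lemma}

\section{Upper Bound Analysis}\label{sec:up}
\subsection{Upper Bound for Every $m\ge n\ln^2n$}
\begin{theorem}\label{thm:R}
There is a constant $G_0$ such that, for $G_0\le G\le\ln\ln n$ and $m\ge n\ln^2n$, the process $\R(G)$ satisfies $\Pr(\Gap(m)>G)\le n^{-10}$ and $\E[\Gap(m)]\le G+1$.
\end{theorem}
\begin{proof}
Let $m_0=m-\lfloor n\ln^2n\rfloor$. We assume the conclusion of Lemma~\ref{lem:base} at all times in $[m_0+Wn,m]$, and we deduce at most $2G+J$ further bounds, one after another. Each is obtained by applying Lemma~\ref{lem:step} at every time of an interval that ends at $m$ and starts $Wn$ steps later than the previous interval. As $(2G+J+2)W=o(\ln^2n)$, the last interval contains $[m-Wn,m]$. All parameters below are deterministic, and there are fewer than $n^2$ applications of the two lemmas. The total failure probability is therefore below $n^{-10}$.

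{\bf Part A:} At most a fraction $e^{-D_2}$ of $V_1$ is full.

Suppose that we have the bound $\nu_1(h)\le e^{-f}$, where $h\ge0$ and $f\ge4\ell$. By property (i), a bin of $V_2$ with score above $h$ receives the next ball with probability at most $e^{-f}/n_2\le e^{-f/2}/n$. Apply Lemma~\ref{lem:step} to $V_2$ with threshold $ah$, $\rho=e^{-f/2}$ and $k=a/\ell$. Since $1/a\le1/\ell$, we obtain
\[
\nu_2(h+2/\ell)\le e^{-f'},\qquad f'=\frac{fa}{200\ell}.
\]
In turn, a bin of $V_1$ with score above $h+2/\ell$ receives the next ball with probability at most $2e^{-f'}/n\le e^{-f'/2}/n$. Apply Lemma~\ref{lem:step} to $V_1$ with $\rho=e^{-f'/2}$ and $k=1/\ell$. This gives
\[
\nu_1(h+1+3/\ell)\le\exp\Big(-\frac{fG}{40000\,\ell^5}\Big)\le\exp\Big(-\frac{fG}{\ell^6}\Big).
\]
Start from $h=\theta$ and $f=4\ell$, and repeat this pair of steps
\[
I=\Big\lfloor\frac{U-1-\theta}{1+3/\ell}\Big\rfloor=G-O(G/\ell)
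\]
times. The final threshold is at most $U-1$, and the final exponent satisfies
\[
\ln f\ge I(\ell-6\ln\ell)\ge G(\ell-7\ln\ell)=\ln D_2 .
\]
A bin of $V_1$ is full exactly when its score exceeds $U-1$, so Part A follows.

{\bf Part B:} For $3\le j\le J$, at most a fraction $e^{-D_j}$ of $V_j$ is full.

Use Part A if $j=3$, and the bound for $V_{j-1}$ otherwise. By property (ii) and the independence of the probes, a bin of $V_j$ with a positive score receives the next ball with probability at most
\[
e^{-D_{j-1}}/n_j\le e^{-D_{j-1}}D_j^2/n\le e^{-D_{j-1}/2}/n .
\]
A bin of $V_j$ is full exactly when $y_v>D_j-1$. Lemma~\ref{lem:step}, with $h=0$ and $k=D_j-2$, bounds the full fraction by $\exp(-D_{j-1}(D_j-2)/200)\le e^{-D_j}$.

{\bf Part C:} $\Gap(m)\le G$.

We have $e^{-D_J}\le n^{-2}$. So throughout $[m-Wn,m]$, no bin of $V_J$ is full if $J\ge3$, and no bin of $V_1$ is full if $J=2$. By property (iii), none of the last $Wn$ balls goes to a full bin. A bin that receives one of these balls therefore ends with nonnegative room. Any other bin had room at least $-W/2$ at time $m-Wn$, because $u_v\ge-y_v$, and has gained $W$ since. Thus all rooms are nonnegative at time $m$.

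For the expectation, note that $(\Gap(m)-G)^+\le a\max_v|\hat z_v(m)|$. The square of the right side is at most $2a^2\Phi_{\alpha_0}(m)/\alpha_0^2$, which has expectation at most $n^3$ by (\ref{eq:EPhi}) below. The Cauchy--Schwarz inequality gives $\E(\Gap(m)-G)^+\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
Let $g=g_d(n)$ and $G=\lceil(1+\epsilon)g\rceil+C'$. For a large integer $C'=C'(\epsilon)$ we have $G\ge G_0$ and $D_2\ge16g^g$. Since $g\le g_2(n)=o(\ln\ln n)$, we also have $G\le\ln\ln n$ for large $n$. By Theorem~\ref{thm:R}, it remains to check that $J\le d$.

Put $t_2=g^g$ and $t_{j+1}=e^{t_j}$, so that $t_d\ge\ln n$. If $J>d$, then $D_{j+1}=e^{D_j/4}$ for all $2\le j<d$. Now $D_j\ge16t_j$ implies $D_{j+1}\ge t_{j+1}^4\ge16t_{j+1}$. By induction $D_d\ge16\ln n$, which contradicts $J>d$.
\end{proof}

\subsection{Upper Bound when $m$ Is Known}
\begin{proof}[Proof of Theorem~\ref{thm:known}]
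Let $L=\ln n$, $c=\lceil m/n+\delta\rceil$ and $\sigma=\sqrt{cL}$. We use the following consequence of Bernstein's inequality $O(n)$ times. If a binomial variable has mean at most $N$, where $N\ge4L$, then it is within $3\sqrt{NL}$ of its mean with probability at least $1-2n^{-3}$.

Call $b=\lceil24n\sigma/c\rceil\le n/2$ of the bins \emph{hubs}, and call the others \emph{leaves}. Each ball probes a uniform leaf and an independent uniform hub.

Suppose first that $b=1$, so that $c\ge24n\sigma$. Use the leaf if its load is below $c$, and use the hub otherwise. After $\lceil(n-1)(c+5\sigma)\rceil$ balls, every leaf has been probed at least $c$ times, and the hub holds at most $5n\sigma+1\le c$ balls. No load then exceeds $c$ until more than $cn\ge m$ balls have been placed.

Now let $b\ge2$, so that $b\le48n\sigma/c$. Put $K=\lceil600L\rceil$ and $H=\lceil3Kn/b\rceil=O(\sigma)$. Then $4L\le H\le c/2$. The algorithm has three stages.
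\begin{enumerate}[(1)]
\item Until all leaves have load $c-K$, use the leaf if its load is below $c-K$, and the hub otherwise.
\item Until all hubs have load at least $c-H$, use the hub if its load is below $c-H$, and the leaf otherwise.
\item From then on, use the leaf if its load is below $c$, and the hub otherwise.
\end{enumerate}
We reveal a probe only when the rule needs it. The hubs revealed in stages 1 and 2 may then be read from one i.i.d.\ uniform sequence. The leaves of each stage, and the hubs of stage 3, are read from fresh sequences.

Stage 1 ends within $\lceil(n-b)(c-K+5\sigma)\rceil$ balls, so it sends at most $6n\sigma$ balls to the hubs. This is at most $c/4$ per hub on average, and no hub exceeds $c/2\le c-H$.

Every hub occurs at least $c-H$ times among the first $\lceil b(c-H+5\sigma)\rceil$ terms of the hub sequence. Hence stage 2 sends at most $5b\sigma+1\le250nL$ balls to the leaves. Each leaf gets at most $500L+3\sqrt{500}\,L\le K$ of them.

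When stage 3 starts, every hub has load exactly $c-H$, and every leaf has load between $c-K$ and $c$. Continue until time $m'=cn-\lceil\delta n\rceil\ge m$. Since $bH\ge3Kn$, this takes at least $2Kn$ more balls. Every leaf is therefore probed at least $K$ times and ends with load exactly $c$. The hubs thus receive exactly $bH-\lceil\delta n\rceil$ balls in stage 3, and each gets at most $H-\delta n/b+3\sqrt{HL}$. This is at most $H$, because $H\le4Kn/b$ gives
\[
\frac{3b}n\sqrt{HL}\le6\sqrt{KLb/n}\le1100\,(L^5/c)^{1/4}\le\delta.\qedhere
\]
\end{proof}

\section{Lower Bound on the Maximum Load}\label{sec:lo}
We may assume $\epsilon<1/2$. Let $g=g_d(n)$ be large in terms of $\epsilon$, and put $G=\lceil(1-\epsilon)g\rceil+2$. We condition on the random bits of the algorithm, so that it is deterministic. We identify each tuple with the set $e$ of its bins, so that $1\le|e|\le d$.

\emph{Epoch} $t\ge0$ consists of the balls $tn+1,\ldots,(t+1)n$. Write $u_v[t]=u_v(tn)$. Epoch $t$ is \emph{good} if $\Gap((t+1)n)\le G-1$. In that case each bin $v$ receives at most $u_v[t]$ balls during the epoch, and in particular all $u_v[t]$ are nonnegative. We will show that good epochs are rare.

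The plan is as follows. Suppose that many tuples contain $r$ bins with little room, while their other bins have far more room. Then the algorithm is forced to send a steady stream of balls to those other bins. But the total room is only $Gn$, so bins with that much room are too few to absorb the stream for long.

\subsection{Forcing an Overflow}
For $r\ge2$, integers $1\le X_1\le\cdots\le X_r$ and $0<p\le1$, put
\[
s=X_1+\cdots+X_{r-1}+1,\qquad P=s+X_r,\qquad K=32r^2X_rP,
\]
\begin{equation}\label{eq:Lambda}
\Lambda(X_1,\ldots,X_r;p)=\Big(2+\frac{4X_r}s\Big)^{s}\big(\ln(K/p)+X_r\ln(2r)\big).
\end{equation}
The largest value $X_r$ does not appear in the exponent. For this reason one probe is worth only one exponential.

\begin{lemma}\label{lem:force}
Condition on the history up to the start of an epoch. Let $E$ be a family of sets with $\mu(E)\ge p$, and designate distinct bins $e_1,\ldots,e_r$ in each $e\in E$. Suppose that $n$ is large and $\Lambda=\Lambda(X_1,\ldots,X_r;p)\le\frac12\ln n$. With probability at least $1-n^{-3}$, one of the following happens during the epoch:
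\begin{enumerate}[(a)]
\item for some $e\in E$ and some $j$, the bin $e_j$ receives more than $X_j$ balls;
\item at least $ne^{-\Lambda}$ balls draw a set $e\in E$ and are placed outside $\{e_1,\ldots,e_r\}$.
\end{enumerate}
\end{lemma}

We use the scales $X_1=\lceil G+G/\ell\rceil$ and $X_2=\lceil G^2\ell^4\rceil$. For $r\ge2$ we put
\[
\pi_r=2^{2-r}/X_2,\qquad\Lambda_r=\Lambda(X_1,\ldots,X_r;\pi_{r+1}),\qquad X_{r+1}=\lceil e^{2\Lambda_r}\rceil .
\]
Note that $\Lambda_r\ge X_r$.
\begin{lemma}\label{lem:scales}
$100X_r\Lambda_r\le\ln n$ for $2\le r\le d$.
\end{lemma}

\subsection{Counting the Good Epochs}
Let $E_r(t)$ be the family of sets $e$ with $|e|\ge r$ such that, for each $j\le r$, the $j$th smallest of the rooms $u_v[t]$, $v\in e$, is at most $X_j$. The \emph{type} of epoch $t$ is the least $r\ge1$ with $\mu(E_{r+1}(t))<\pi_{r+1}$. It is determined at the start of the epoch. It is at most $d$, because $E_{d+1}(t)$ is empty.

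Type 1 needs a separate argument, which gives the sharp leading constant. In this case the bins with little room behave almost as under a single choice, and their loads drift apart.
\begin{lemma}\label{lem:one}
Let $t\ge0$ and $G^2\ell^3\le N\le X_2$ be integers. With probability at least $1-n^{-3}$, if epoch $t$ is good and has type $1$, then epoch $t+N$ is not good.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lo}]
Fix $T=\lceil\ln n\rceil+2$ consecutive epochs. By Lemma~\ref{lem:scales}, $T\ge X_d$. We use Lemmas~\ref{lem:force} and~\ref{lem:one} a total of $O(\ln^2n)$ times, so with probability at least $1-1/n$ none of these applications fails.

{\bf Part A:} Type 1.

By Lemma~\ref{lem:one}, a block of at most $X_2$ consecutive epochs contains at most $\lceil G^2\ell^3\rceil$ good epochs of type 1. At most $2T/X_2$ such blocks cover our $T$ epochs. So there are at most $3T/\ell$ good epochs of type 1.

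{\bf Part B:} Type $r\ge2$.

Suppose that epoch $t$ has type $r$. Then $E=E_r(t)\setminus E_{r+1}(t)$ has measure at least $\pi_r-\pi_{r+1}=\pi_{r+1}$. In each $e\in E$, designate the $r$ bins with the smallest rooms, in increasing order of room. Then $u_{e_j}[t]\le X_j$, and every other bin of $e$ has room above $X_{r+1}$. If the epoch is good, outcome (a) of Lemma~\ref{lem:force} is impossible, so outcome (b) holds. For $r=d$ outcome (b) is impossible too, so no good epoch has type $d$. For $r<d$, a good epoch $t$ of type $r$ places at least $ne^{-\Lambda_r}$ balls in bins with $u_v[t]>X$, where $X=X_{r+1}$.

Consider a block of at most $X/2$ consecutive epochs, and let $t_0$ and $t_1$ be its first and last good epochs. Let $Z=\{v:u_v[t_0]>X/2\}$. The rooms $u_v[t_0]$ are nonnegative and sum to $Gn$, so $|Z|\le2Gn/X$. A room grows by at most $1$ per epoch. Hence $Z$ contains every bin with $u_v[t]>X$ for some $t\in[t_0,t_1]$. Since $t_1$ is good, the number of balls that $Z$ receives in epochs $t_0,\ldots,t_1$ is at most
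\[
\sum_{v\in Z}\big(u_v[t_0]+t_1-t_0\big)\le Gn+|Z|X/2\le2Gn .
\]
The block therefore has at most $2Ge^{\Lambda_r}$ good epochs of type $r$. At most $4T/X$ blocks cover our $T$ epochs, so at most $8GTe^{-\Lambda_r}$ of them are good and of type $r$. As $\Lambda_2\ge G^2$ and $\Lambda_{r+1}\ge e^{2\Lambda_r}$, the sum over $r\ge2$ is at most $T/\ell$.

{\bf Part C:} From epochs to balls.

Suppose that $(t+1)n\le m<(t+2)n$ and $\Gap(m)\le G-2$. Then every load at time $(t+1)n$ is below $t+G$, so epoch $t$ is good. Among the given values of $m$, at most $n$ are less than $n$. The others correspond in this way to at most $T$ consecutive epochs. By Parts A and B, at most $n(1+4T/\ell)\le\epsilon n\ln n$ of the values have $\Gap(m)\le G-2$. Since $G-2\ge(1-\epsilon)g$, the theorem follows.
\end{proof}

\section{Proof of Lemmas}\label{sec:lemmas}
\subsection{Proof of Lemma~\ref{lem:drift}}
Fix the current state, and let $S_v=\sinh(\alpha\hat z_v)$. All expectations are over the next probes $v_1,\ldots,v_J$. Put
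\[
A=\E|S_{v_1}|+\E|S_{v_2}|,\qquad B=\sum_{j\ge3}\lambda_j\E|S_{v_j}|,\qquad\Delta=\E|S_{v_1}-S_{v_2}| .
\]
Since $\cosh\le1+|\sinh|$ and $a\lambda\le1$, we have $\Phi_\alpha\le n(2+A+B)$.

{\bf Part A:} The expected change of $\Phi_\alpha/\alpha$ is at most
\begin{equation}\label{eq:d1}
-\lambda\Delta+(2\alpha+5\eta)A-(1-3\alpha)B+2\alpha .
\end{equation}
As a function of $y_v$, the term of bin $v$ is continuously differentiable, with derivative $\alpha S_v$. Within distance $1$ of the current point, its second derivative is at most $2\alpha^2(1+|S_v|)$ wherever it exists. Let $v^*$ be the bin that receives the ball, and let $\psi(s)=s+\alpha|s|$. By Taylor's formula, the change of $\Phi_\alpha/\alpha$ is at most
\begin{equation}\label{eq:d2}
\psi(S_{v^*})+\alpha-\frac1n\sum_vS_v+\alpha(1+A+B).
\end{equation}
Let $\sigma=\min(S_{v_1},S_{v_2})$. In both cases of the rule, $S_{v^*}\le\sigma$. Also $S_{v^*}\le S_{v_j}$ for every $j\ge3$ with $S_{v_j}<0$. The function $\psi$ is increasing, so $\psi(S_{v^*})$ is at most any convex combination of the corresponding values of $\psi$. Give weight $2\lambda_j$ to each such $j$, and the remaining weight to $\sigma$. As $S_v\le0$ in the reservoirs, this yields
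\[
\psi(S_{v^*})\le\sigma+(\alpha+4\eta)|\sigma|-2(1-\alpha)\sum_{j\ge3}\lambda_j|S_{v_j}| .
\]
Moreover $\E|\sigma|\le A$, and since $\lambda\le1/2$,
\[
\sigma\le(1-\lambda)S_{v_1}+\lambda S_{v_2}-\lambda|S_{v_1}-S_{v_2}| .
\]
Finally, $\frac1n\sum_vS_v=(1-\lambda-\eta)\E S_{v_1}+\lambda\E S_{v_2}-B$. Substituting into (\ref{eq:d2}) gives (\ref{eq:d1}).

{\bf Part B:} Let $Z$ be the score of a random bin of $V_1\cup V_2$, chosen with probability proportional to $a_v$, and let $\bar z=\E Z$. Then
\begin{equation}\label{eq:d3}
A\le35\Delta+4\sinh(2\alpha|\bar z|).
\end{equation}
By the independence of $v_1$ and $v_2$, some real $s$ has $\E|S_{v_1}-s|\le\Delta$. Then $\E|S_{v_2}-s|\le2\Delta$, so $A\le3\Delta+2|s|$. The variable $S=\sinh(\alpha Z)$ is a mixture of $S_{v_1}$ and $S_{v_2}$, so $\E|S-s|\le2\Delta$. It suffices to show that $|s|\le\max\{16\Delta,\,2\sinh(2\alpha|\bar z|)\}$.

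Suppose not. By symmetry assume $s>0$, and define $\zeta$ by $\sinh(\alpha\zeta)=s/2$. Then $\zeta>2|\bar z|$. Markov's inequality gives $\Pr(Z<\zeta)\le4\Delta/s\le1/4$. Hence $\E Z^-=\E Z^+-\bar z\ge\zeta/4$, while $p=\Pr(Z<0)\le1/4$. By the convexity of $\sinh$ on $[0,\infty)$,
\[
2\Delta\ge\E S^-\ge p\sinh\Big(\frac{\alpha\zeta}{4p}\Big)\ge\frac14\sinh(\alpha\zeta)=\frac s8 .
\]
This contradicts $s>16\Delta$.

{\bf Part C:} By properties (iii) and (iv) and by (\ref{eq:small}), we have $0\le\bar z\le1+\xi$, where $\xi=\sum_{j\ge3}\lambda_j\E z_{v_j}^-$. Since $2\eta\le1$, convexity gives $\sinh(2\alpha\xi)\le2B$. Using $\sinh(x+y)\le e^x\sinh y+\sinh x$ for $x,y\ge0$, we get $\sinh(2\alpha\bar z)\le3B+1$. Thus (\ref{eq:d3}) gives $35\Delta\ge A-12B-4$.

We also have $2\alpha+5\eta\le7\lambda/500\le\lambda/70$. Therefore (\ref{eq:d1}) is at most
\[
-\frac{\lambda}{70}(A+B)+\frac\lambda2\le\lambda\Big(1-\frac{\Phi_\alpha}{70n}\Big),
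\]
which proves the lemma.

\subsection{Proof of Lemma~\ref{lem:base}}
Initially $|\hat z_v|\le G$ for all $v$, so $\Phi_{\alpha_0}(0)\le2n\ln n$. By Lemma~\ref{lem:drift}, at every time $i$,
\begin{equation}\label{eq:EPhi}
\E\Phi_{\alpha_0}(i)\le\max\{\Phi_{\alpha_0}(0),70n\}\le n^2 .
\end{equation}
Let $\mathcal K_i$ be the event that $|\hat z_v(i)|\le22\ln n/\alpha_0$ for all $v$. By Markov's inequality, it fails with probability at most $n^{-19}$. On $\mathcal K_i$, every main bin has $y_v\le22a\ln n/\alpha_0\le W/2$. A reservoir bin always has $y_v\le2\ln n\le W/2$.

Now let $\alpha=\alpha_0/220$ and $\gamma=\alpha\lambda/(70n)$. Then $(1-\gamma)^{Wn}\le1/n$. On $\mathcal K_i$, each $\cosh(\alpha\hat z_v)$ is at most $n^{0.1}$. Hence $\Phi_\alpha(i)\le2n^{1.1}$, and the next step changes $\Phi_\alpha$ by at most $n^{0.1}$. Define
\[
\xi_i=\mathbf 1_{\mathcal K_i}\big(\Phi_\alpha(i+1)-\E[\Phi_\alpha(i+1)\mid\text{history up to }i]\big).
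\]
These are martingale differences bounded by $2n^{0.1}$. If $\mathcal K_i$ holds for all $i\in[m-Wn,m]$, then Lemma~\ref{lem:drift} gives
\[
\Phi_\alpha(m)\le2n^{0.1}+70n+\sum_{i=m-Wn}^{m-1}(1-\gamma)^{m-1-i}\xi_i .
\]
By Azuma's inequality, the sum exceeds $n$ with probability at most $\exp(-n^{0.8}/(8W))$. So with probability at least $1-n^{-17}$, all these events $\mathcal K_i$ hold and $\Phi_\alpha(m)\le100n$. Since $\alpha\theta=5\ell$ and $n_1\ge n/2$, we then have $\nu_1(\theta)\le400e^{-5\ell}\le G^{-4}$.

\subsection{Proof of Lemma~\ref{lem:step}}
In each of the last $Wn$ steps we mark at most one bin of $V_j$. If the bound in (b) holds before the step, and the ball goes to a bin of $V_j$ with $y_v>h$, we mark that bin. In all other cases we use extra randomness, in such a way that each bin of $V_j$ is marked with conditional probability exactly $\rho/n$ given the past. This is possible because $n_j\rho/n\le1$. The marks of different steps are then i.i.d.

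Let $M_v(s)$ be the number of marks of $v$ in the last $s$ steps, and put
\[
Q_v=\max_{0\le s\le Wn}\Big(M_v(s)-\frac s{2n}\Big).
\]
We claim that $y_v(m)\le h+1+Q_v$ on $\mathcal H$. Suppose first that $y_v(m-s)\le h$ for some $s\le Wn$, and take the least such $s$. Every later ball in $v$ is marked, except possibly ball $m-s+1$. So $y_v(m)\le h+1+M_v(s)-s/n$. If there is no such $s$, then $y_v(m)\le W/2+M_v(Wn)-W\le Q_v$. This proves the claim.

Since $1+(\rho/n)(1/\rho-1)\le e^{1/n}\le\rho^{-1/(2n)}$, the sequence $\rho^{-(M_v(s)-s/(2n))}$ is a nonnegative supermartingale in $s$. The maximal inequality gives $\Pr(Q_v>k)\le\rho^k$.

Let $N$ be the number of bins of $V_j$ with $Q_v>k$. If $\rho^k\le n^{-20}$, then $N=0$ with probability at least $1-n^{-19}$. Otherwise $\rho^{k/100}\ge n^{-1/5}$. Changing the mark of one step changes $N$ by at most $1$. By McDiarmid's inequality, $N\le\rho^kn_j+n^{2/3}$ except with probability $\exp(-2n^{1/3}/W)\le n^{-19}$. Each of these two terms is at most $\frac12\rho^{k/100}n_j$, because $\rho^k\le1/4$ and $n_j\ge n/(4\ln^2n)$.

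\subsection{Proof of Lemma~\ref{lem:force}}
We have $P\le K\le e^\Lambda\le\sqrt n$. Take $P$ consecutive phases inside the epoch, each of $\tau=\lfloor n/P\rfloor\ge n/(2P)$ balls. We stop as soon as (a) or (b) occurs. Until then we maintain a family $F\subseteq E$, sets of bins $Y_1,\ldots,Y_r$, and counters $c_1,\ldots,c_r$ with two properties:
\begin{itemize}
\item $e_j\in Y_j$ for all $e\in F$ and all $j$;
\item every bin of $Y_j$ has received at least $c_j$ balls in this epoch.
\end{itemize}
Initially $F=E$, each $Y_j$ is the set of all bins, and each $c_j$ is $0$. Write $q=\mu(F)$ and
\[
b_0=\ln\frac Kq,\qquad b_j=\ln\frac{K|Y_j|}{nq}\le b_0\quad(1\le j\le r).
\]

{\bf Part A:} One phase. Suppose that $b_0\le\Lambda$ at its start. Then $\tau q/8\ge ne^{-\Lambda}\ge\sqrt n$.

Let $\deg_j(v)=\mu\{e\in F:e_j=v\}$. Call $e\in F$ \emph{regular} if $\deg_j(e_j)\ge q/(2r|Y_j|)$ for every $j$. The sets of $F$ that are not regular have total measure at most $q/2$. By a Chernoff bound, at least $\tau q/4$ balls of the phase draw a regular set, except with probability $e^{-\tau q/16}\le e^{-\sqrt n/2}$.

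If half of these balls are placed outside their designated bins, then (b) holds. Otherwise there is an index $j$ such that at least $\tau q/(8r)$ of them are placed in their $j$th designated bin. Let $Y_j'\subseteq Y_j$ be the set of bins that receive those balls. Unless (a) holds, $|Y_j'|\ge\tau q/(8rX_r)$.

Replace $Y_j$ by $Y_j'$, replace $F$ by $\{e\in F:e_j\in Y_j'\}$, and increase $c_j$ by one. We call this a \emph{$j$-step}. It preserves both properties. By regularity, the new measure satisfies
\[
q'\ge|Y_j'|\frac q{2r|Y_j|}\ge\frac{nq^2}{K|Y_j|}=qe^{-b_j}.
\]
The first inequality bounds the new value of $b_j$, and the whole chain bounds the new value of $b_0$:
\begin{equation}\label{eq:b}
b_j'\le b_j+\ln(2r),\qquad b_0'\le b_0+b_j .
\end{equation}

{\bf Part B:} The bound $b_0\le\Lambda$ persists.

Until (a) occurs, $c_j\le X_j$ for all $j$. So there are at most $s-1$ steps with $j<r$. They divide the $r$-steps into runs of lengths $h_1,\ldots,h_s\ge0$, with $\sum_ih_i\le X_r$.

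Let $\beta=\max\{b_0,X_r\ln(2r)\}$. By (\ref{eq:b}), any step at most doubles $\beta$. During a run that starts from the value $\beta$, (\ref{eq:b}) also gives $b_r\le\beta+X_r\ln(2r)\le2\beta$. A run of length $h$ therefore multiplies $\beta$ by at most $1+2h$. By the inequality of arithmetic and geometric means, the total factor is at most
\[
2^{s-1}\prod_{i=1}^s(1+2h_i)\le(2+4X_r/s)^s .
\]
Initially $\beta\le\ln(K/p)+X_r\ln(2r)$. By (\ref{eq:Lambda}), $b_0\le\Lambda$ at the start of every phase.

If all $P$ phases ended in a step, we would have $\sum_jc_j=P>\sum_jX_j$, which implies (a). The total failure probability is at most $Pe^{-\sqrt n/2}\le n^{-3}$.

\subsection{Proof of Lemma~\ref{lem:scales}}
Put $t_2=(g-1)^{g-1}$ and $t_{r+1}=e^{t_r}$. By the minimality of $g$, we have $t_d<\ln n$. We show by induction that $100X_r\Lambda_r\le t_r$.

For $r=2$ we have $s=(1+o(1))G$ and $2+4X_2/s=G^{1+o(1)}$ as $G\to\infty$. The second factor in (\ref{eq:Lambda}) is $G^{O(1)}$. Hence $\ln(100X_2\Lambda_2)=(1+o(1))G\ln G\le\ln t_2$.

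Now let $r\ge2$ and $X=X_{r+1}\ge e^{2X_r}$. In the formula for $\Lambda_{r+1}$, the exponent $s$ is at most $2X_r$, the base is at most $X$, and the second factor is at most $X^2$. So $\ln\Lambda_{r+1}\le3X_r\ln X\le9X_r\Lambda_r$. Since $X\le\Lambda_{r+1}$,
\[
\ln(100X_{r+1}\Lambda_{r+1})\le5+18X_r\Lambda_r\le t_r=\ln t_{r+1}.
\]

\subsection{Proof of Lemma~\ref{lem:one}}
Condition on the history up to time $tn$. We may assume that the type is $1$ and that all $u_v[t]$ are nonnegative. Let
\[
A=\{v:u_v[t]\le X_1\},\qquad Z=\{v:u_v[t]>X_2\}.
\]
The rooms sum to $Gn$, so $|A|\ge n/(\ell+1)$ and $|Z|\le Gn/X_2$. A set $e$ that meets $A$ either belongs to $E_2(t)$ or has exactly one bin outside $Z$.

Consider the next $Nn$ balls. Let $R_v$ be the number placed in bin $v$. For $v\in A$, let $Y_v$ be the number whose set satisfies $e\setminus Z=\{v\}$. The number of balls whose set lies in $E_2(t)$ has mean at most $Nn\pi_2\le n$. It is at most $2n$ except with probability $e^{-n/3}$, and we assume this.

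Suppose that epoch $t+N$ is good. Then $R_v=N+u_v[t]-u_v[t+N]$ with both rooms nonnegative. Hence
\[
\sum_v|R_v-N|\le2Gn,\qquad\sum_{v\in Z}R_v\le N|Z|+Gn\le2Gn .
\]
For $v\in A$, the counts $R_v$ and $Y_v$ differ only through balls placed in $Z$ and balls whose set lies in $E_2(t)$. Each such ball affects at most one $v$. Therefore
\begin{equation}\label{eq:one}
\sum_{v\in A}|Y_v-N|\le2Gn+2Gn+2n\le6Gn .
\end{equation}

The variables $Y_v$ do not depend on the later decisions of the algorithm, and we show that (\ref{eq:one}) is unlikely. Each $Y_v$ is binomial with $Nn$ trials. We claim that $\E|Y_v-N|\ge\sqrt N/8$. This is clear if $|\E Y_v-N|\ge N/2$. Otherwise the variance $\sigma^2$ of $Y_v$ is at least $N/4$, and its fourth central moment is at most $3\sigma^4+\sigma^2\le4\sigma^4$. H\"older's inequality gives $\E|Y_v-\E Y_v|\ge\sigma/2$. The claim follows, because $\E|Y_v-\E Y_v|\le2\E|Y_v-N|$.

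The left side of (\ref{eq:one}) thus has mean at least $nG\ell^{3/2}/(8(\ell+1))\ge7Gn$. Changing the set of one ball changes it by at most $2$. By McDiarmid's inequality, (\ref{eq:one}) has probability at most $e^{-n/(2N)}$. Since $N\le\ln n$ by Lemma~\ref{lem:scales}, the lemma follows.

\section{Conclusion and Future Work}\label{sec:con}
In the heavily loaded case, the best gap that $d$ non-adaptive probes can maintain is $(1+o(1))\ln^{(d)}n/\ln^{(d+1)}n$. The familiar order $\ln\ln n/d$ is optimal for $n$ balls, but not once there is space below the average to work with.

Three questions remain. The first is how the optimal gap passes from V\"ocking's bound at $m=n$ to $g_d(n)$ at $m=n\ln^2n$. The second is the optimal gap when $k$ balls share $d$ non-uniform probes, for which we have only the upper bound $O(g_{\lfloor d/k\rfloor}(n))$ when $d\ge2k$. The third is whether reservoirs give the same gain when balls may also be deleted.

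\end{document}
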